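# Embeddability of compacta in codimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an $n$-dimensional compactum $X$ embeds in $\mathbb R^m$, where $m\ge n+3$, if and only if its weighted subsets of at most $k$ points can be embedded in $\mathbb R^m$ in a continuous way. Here $k$ is any positive integer with $k(m-n-2)\ge n-1$. For $k=2$ this is the deleted product criterion, which fails outside the metastable range. Beyond that range the result is new, as far as we know, even for polyhedra.

The proof builds a substitute for the complement of $X$ out of finite subsets, and realizes it by bounded surgery. As applications, in codimension $\ge3$ a compactum embeds in $\mathbb R^m$ iff its suspension embeds in $\mathbb R^{m+1}$, and an acyclic compactum $X$ embeds in $\mathbb R^m$ iff $X\times I$ embeds in $\mathbb R^{m+1}$.

## 1. Introduction

An embedding of $X$ in $\mathbb R^m$ yields an equivariant map from $X\times X\setminus\Delta$ to $S^{m-1}$. The converse holds for $n$-polyhedra if $2m\ge3(n+1)$, by the Haefliger–Weber theorem [Web]. Melikhov and Shchepin [MS] proved it for all $n$-dimensional compacta if $2m>3(n+1)$. It fails, already for polyhedra, whenever $\max(4,n)\le m<\frac32(n+1)$ (see [SSS]). This leaves the following question.

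**Problem 1.1.** *Is embeddability of a compactum, or at least of a polyhedron, in codimension $\ge3$ equivalent to a homotopy-theoretic condition on its finite configurations?*

Let $P_kX$ be the compactum of probability measures on $X$ supported on at most $k$ points, with the weak topology. We call a map
$$F\colon P_kX\times X\to\mathbb R^m$$
a *$k$-embedding* of $X$ if each $F_\mu=F(\mu,\cdot)$ is injective on the support of $\mu$. An embedding is a $k$-embedding that does not depend on $\mu$.

**Theorem 1.2.** *Let $X$ be an $n$-dimensional compactum and $m\ge n+3$. Let $k\ge1$ satisfy*
$$k(m-n-2)\ge n-1.$$
*Then $X$ embeds in $\mathbb R^m$ if and only if it admits a $k$-embedding in $\mathbb R^m$.*

This follows from Theorems 2.1 and 2.4 and Criterion 2.5. If $X$ is a polyhedron, the embedding can then be made PL by Bryant's approximation theorem [Br].

Only continuity links the maps $F_\mu$ for different $\mu$. Passing from $j-1$ to $j$ points amounts to finding a section, with prescribed behavior at infinity, over the space of $j$-point subsets of $X$ (see the proof of Theorem 2.1). So the condition has the same nature as the deleted product condition.

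**Example 1.3 (small $k$).** Every compactum has a $1$-embedding, and for $k=1$ the inequality reads $m\ge2n+1$.

For $k=2$ it reads $2m\ge3(n+1)$. A $2$-embedding gives the nowhere zero equivariant map $(x,y)\mapsto F_\mu(x)-F_\mu(y)$, where $\mu=\frac12(\delta_x+\delta_y)$. Conversely, given an equivariant $\alpha\colon X\times X\setminus\Delta\to S^{m-1}$, put $a(x,y)=\operatorname{dist}(x,y)\,\alpha(x,y)$ and $a(x,x)=0$. Then $F_\mu(x)=\int a(x,y)\,d\mu(y)$ is a $2$-embedding.

Our concern is with $k\ge3$. Three points suffice when $3m\ge4n+5$, for instance for $4$-dimensional compacta in $\mathbb R^7$. For $n\ge2$, one can take $k=n-1$ in every codimension $\ge3$.

The method also gives the following result. It was proved in [MS; Corollaries 4.4, 4.7] for $2m>3(n+1)$.

**Theorem 1.4.** *Let $X$ be an $n$-dimensional compactum, $m\ge n+3$ and $j\ge1$.*

*(a) $X$ embeds in $\mathbb R^m$ iff the $j$-fold suspension $\Sigma^jX$ embeds in $\mathbb R^{m+j}$.*

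*(b) If $X$ is acyclic, it embeds in $\mathbb R^m$ iff $X\times I^j$ embeds in $\mathbb R^{m+j}$.*

For smooth manifolds, the analogue of Problem 1.1 is answered by the embedding calculus of Goodwillie, Klein and Weiss [GW], [GK], where the same inequality appears. Versions for locally flat embeddings of manifolds are due to Boavida de Brito and Weiss [BW] and to Krannich and Kupers [KK]. For complexes, Arone and Krushkal [AK] defined a tower of obstructions to embeddability, without claiming completeness. Their tower accounts for forgetting points. A $k$-embedding also accounts for collisions of points.

We do not use the convergence theorems just cited, but we borrow several ideas. Tillmann and Weiss [TW], [Ti] expressed the complement of a submanifold or subcomplex of codimension $\ge3$ as a homotopy limit of complements of finite sets. We use a similar formula to *define* a complement when no embedding is given. The induction in Lemma 3.3 is modelled on [GW]. Realizing a homotopy complement by surgery goes back to Browder, Casson, Sullivan and Wall [Wa2; §11]; controlled surgery was applied to embeddings of homology manifolds by Bryant and Mio [BM]. Replacing a compactum by an infinite polyhedron that it compactifies is the telescope approach of [MS].

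We make no claim about codimensions $\le2$, and we do not prove that the bound on $k$ is optimal for $k>2$.

**Organization of the paper.** The three steps leading to Theorem 1.2 are stated in §2 and proved in §3. Theorem 1.4 is proved in §4.

## 2. Formal embeddings and formal complements

Compacta are metrizable, and $X$ is nonempty. Coefficients are integral, and cohomology of compacta is Čech cohomology. A $q$-connected space, $q\ge-1$, is nonempty.

For $\theta>0$ let $A_\theta(\mu)$ be the set of points of $\mu$-mass at least $\theta$. The set of pairs $(\mu,x)\in P_kX\times X$ with $x\in A_\theta(\mu)$ is compact. Call $F\colon P_kX\times X\to\mathbb R^m$ a *$(k,\theta)$-embedding* if each $F_\mu$ is injective on $A_\theta(\mu)$. We say that $X$ *formally embeds* in $\mathbb R^m$ if it has a $(k,\theta)$-embedding for all $k$ and $\theta$.

**Theorem 2.1.** *With $n,m,k$ as in Theorem 1.2, if $X$ has a $k$-embedding in $\mathbb R^m$, then it formally embeds in $\mathbb R^m$.*

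Now place $X$ in the boundary of a ball $B^N$, $N>m$, and put $W=B^N\setminus X$. This polyhedron will serve as the telescope.

A *space over $W$* is a space $Y$ with a function $\pi\colon Y\to W$, which need be neither continuous nor proper. For open $O\subset B^N$ put $Y_O=\pi^{-1}(O)$. A *chain complex over $W$* is a chain complex $D$ with subcomplexes $D_O$, increasing with $O$, such that $D_{B^N}=D$. The singular chains of a pair over $W$ are an example. Another is the complex $C_c^*(W)$ of singular cochains with compact support, where $C_c^*(W)_O$ consists of the cochains vanishing outside a compact subset of $O\cap W$.

A map $Y\to Y'$ is *controlled* if for every $x\in X$ and every neighborhood $O$ of $x$ it sends $Y_{O'}$ into $Y'_O$ for some neighborhood $O'$ of $x$. The same definition applies to chain maps.

A property holds *everywhere* if it holds for the object itself and, in the pro-sense, for the inverse system indexed by the neighborhoods of each $x\in X$. Thus $Y$ is everywhere $q$-connected if it is $q$-connected and each neighborhood $O$ of each $x\in X$ contains a neighborhood $O'$ such that $Y_{O'}\neq\emptyset$ and all maps $S^j\to Y_{O'}$, $j\le q$, are null-homotopic in $Y_O$. A *$q$-equivalence* is a controlled chain map that is everywhere an isomorphism on $H_j$ for $j\le q$. For $q=\infty$ we speak of an *equivalence*.

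**Definition 2.2.** A *formal complement* of $X$ in dimension $m$ is a pair of spaces $(\mathcal V,\mathcal C)$ over $W$ such that

1. $\mathcal C$ is everywhere $1$-connected;
2. $\mathcal V$ is everywhere $(N+5)$-connected;
3. $C_*(\mathcal V,\mathcal C)$ is joined to $C_c^{m+1-*}(W)$ by a zigzag of $(N+5)$-equivalences.

**Example 2.3 (a genuine complement).** Let $X\subset S^m=\partial D^{m+1}$, where $\dim X\le m-3$ and $m\ge5$. By Shtan'ko's approximation theorem [Sh] we may assume that small loops in $S^m\setminus X$ contract in small subsets of $S^m\setminus X$. Put
$$(\mathcal V,\mathcal C)=(D^{m+1}\setminus X,\ S^m\setminus X).$$
For $u\in\mathcal V$ choose a nearest point of $X$, and let $\pi(u)$ lie on the radius of $B^N$ through that point, at depth $\min(1,\operatorname{dist}(u,X))$. Then the sets $\mathcal V_O$, $O\ni x$, are cofinal with the traces of the neighborhoods of $x$ in $D^{m+1}$. Conditions 1 and 2 hold.

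Extend the identity of $X$ to a map $B^N\to D^{m+1}$ sending $W$ into $\mathcal V$. Together with Poincaré duality, this gives controlled chain maps
$$C_*(\mathcal V,\mathcal C)\leftarrow C_c^{m+1-*}(\mathcal V)\to C_c^{m+1-*}(W).$$
The first is an equivalence. So is the second: both $H_c^{*+1}(\mathcal V)$ and $H_c^{*+1}(W)$ equal $\tilde H^*(X)$, and both systems at $x$ are pro-isomorphic to $\{H_c^*(O\cap X)\}$, because half-spaces have $H_c^*=0$.

**Theorem 2.4.** *If an $n$-dimensional compactum $X$ formally embeds in $\mathbb R^m$, $m\ge n+3$, then $X\sqcup pt$ has a formal complement in dimension $m$.*

**Criterion 2.5.** *If a compactum has a formal complement in dimension $m\ge6$, then it embeds in $S^m$.*

The criterion follows from Lemmas 3.7–3.9.

To deduce Theorem 1.2 we may assume $m\le2n$, by the Menger–Nöbeling theorem. Then $m\ge6$. The three results above embed $X\sqcup pt$ in $S^m$, and hence $X$ in $\mathbb R^m$.

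## 3. Proofs

### Cubes and sections

A cubical diagram of spaces is *$c$-cartesian* if the map from its initial vertex to the homotopy limit of the other vertices is $c$-connected. We use two forms of Goodwillie's higher Blakers–Massey theorem [Go; 2.3, 2.6].

**(BM1)** A strongly cocartesian $j$-cube whose edges at the initial vertex are $(a+1)$-connected is $(1+ja)$-cartesian.

**(BM2)** Let $a_1,\dots,a_p\ge0$. Suppose that each face of a $p$-cube that contains the terminal vertex, with set of directions $J\ne\emptyset$, is $(1+\sum_{i\in J}a_i)$-cartesian. Then the cube is $(p+\sum a_i)$-cocartesian. Hence the total homotopy fiber of the cube of singular chain complexes is acyclic in degrees $\le\sum a_i$.

By (BM1), if $S\subset\mathbb R^m$ has $j$ points, the cube of complements $\mathbb R^m\setminus T$, $T\subset S$, is $(1+j(m-2))$-cartesian. It follows that the cube of spaces of injections $T\to\mathbb R^m$, $T\subset S$, is $(1+(j-1)(m-2))$-cartesian. Indeed, its edges in one direction are fibrations, whose fibers form a $(j-1)$-cube of complements.

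For a finite set $S$ let $P(S)$ be the simplex of probability measures on $S$.

**Lemma 3.1.** *Let $1\le|S|\le1/\theta$. Let $\Omega_T$, $T\subset S$, be open subsets of a Euclidean space that decrease as $T$ increases, with $\Omega_\emptyset$ contractible. For closed $R\subset P(S)$ let $\operatorname{Sec}R$ be the space of maps $e$ on $R$ with $e(\mu)\in\Omega_{A_\theta(\mu)}$. If the cube $\{\Omega_T\}$ is $c$-cartesian, then $\operatorname{Sec}P(S)\to\operatorname{Sec}\partial P(S)$ is a $c$-connected Serre fibration. Evaluation at the barycenter is a homotopy equivalence $\operatorname{Sec}P(S)\to\Omega_S$.*

*Proof.* The set of pairs $(\mu,u)$ with $u\in\Omega_{A_\theta(\mu)}$ is open. Take a compact family in $\operatorname{Sec}R$ and a homotopy of its restriction to a closed $R'\subset R$. Extend this by Tietze's theorem to a homotopy $e_t$ of the family. The constraints hold over a neighborhood of $R'$. If $\chi$ is a cut-off function for that neighborhood, then $e_{t\chi(\mu)}(\mu)$ satisfies them over all of $R$. Thus all restriction maps are Serre fibrations, and $\operatorname{Sec}\partial P(S)$ is the homotopy limit of the $\operatorname{Sec}P(T)$, $T\subsetneq S$.

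The set $A_\theta(\mu)$ does not decrease as $\mu$ moves straight to the barycenter of $P(T)$, where it equals $T$. So the inclusion of the constants $\Omega_T\to\operatorname{Sec}P(T)$ is a homotopy equivalence. It is natural in $T$. ∎

The next lemma is a variant of Uspenskij's selection theorem [Us]. We write $\mathcal B_\varepsilon$ for the open $\varepsilon$-ball about $0$ in a Banach space $\mathcal B$, with $\mathcal B_\infty=\mathcal B$.

**Lemma 3.2.** *Let $Z$ be a compactum and $Z_0$ a closed subset with $\dim(Z\setminus Z_0)\le d$. Let $\Phi\subset(Z\setminus Z_0)\times\mathcal B$ be open, with $(d-1)$-connected fibers $\Phi(z)$. Assume:*

$(*)$ *for each $z_0\in Z_0$ and $\varepsilon>0$ there is a $\delta>0$ such that, for all $z\notin Z_0$ near $z_0$, some $(d-1)$-connected set lies between $\Phi(z)\cap\mathcal B_\delta$ and $\Phi(z)\cap\mathcal B_\varepsilon$.*

*Then there is a map $\varphi\colon Z\to\mathcal B$ with $\varphi|_{Z_0}=0$ and $\varphi(z)\in\Phi(z)$ for $z\notin Z_0$.*

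*Proof.* By $(*)$ and compactness, we can successively choose continuous functions $\varepsilon_0\le\dots\le\varepsilon_d\colon Z\setminus Z_0\to(0,\infty]$, tending to $0$ at $Z_0$, with the following property. The sets $\Phi_i(z)=\Phi(z)\cap\mathcal B_{\varepsilon_i(z)}$ are nonempty, and a $(d-1)$-connected set lies between $\Phi_{i-1}(z)$ and $\Phi_i(z)$. It suffices to find a continuous selection of $\Phi_d$.

We construct locally finite open covers $\mathcal U_0,\dots,\mathcal U_d$ of $Z\setminus Z_0$. Let $N_i$ be the complex whose simplices are collections of members of $\mathcal U_0,\dots,\mathcal U_i$, at most one from each cover, whose closures have a common point. Let $N_i(z)$ be the finite subcomplex spanned by the members whose closures contain $z$. Along with the covers we construct maps $f\colon N_i\to\mathcal B$ with $f(N_i(z))\subset\Phi_i(z)$.

Given $f$ on $N_{i-1}$, extend $f|_{N_{i-1}(z)}$, for each $z$, to a map of the cone into $\Phi_i(z)$. For $z'$ in a neighborhood of $z$ we have $N_{i-1}(z')\subset N_{i-1}(z)$, and the image of the cone lies in $\Phi_i(z')$. Choose $\mathcal U_i$ with closures refining these neighborhoods, and use the cones to extend $f$.

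Since $Z\setminus Z_0$ is a union of $d+1$ sets of dimension $\le0$, each $\mathcal U_i$ can be shrunk to a disjoint open family so that these families together still cover. Compose the resulting canonical map $Z\setminus Z_0\to N_d$ with $f$. ∎

Let $\exp_jX$ be the space of nonempty subsets of $X$ with at most $j$ points. A *family* will mean a closed subset $Z\subset\exp_jX$ that contains all nonempty subsets of its members. Put $P(Z)=\bigcup_{S\in Z}P(S)$.

We shall apply Lemma 3.2 to families $Z_0\subset Z$ such that all proper nonempty subsets of members of $Z$ lie in $Z_0$. The space $\mathcal B$ will consist of vector-valued maps on $P(Z)$ that vanish on $P(Z_0)$. Two remarks apply.

- The formula $\mu\mapsto\varphi(S)(\mu)$, $\mu\in P(S)$, defines a continuous map on $P(Z)$, since $P(Z)$ is a quotient of the compactum of such pairs $(S,\mu)$.
- Restriction of functions to a closed subset has convex fibers and a linear norm-preserving section (Dugundji). So a set of restricted functions is homotopy equivalent to its preimage, and the same holds within norm balls.

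### Adding points

*Proof of Theorem 2.1.* Let $j>k$ and $\theta\le1/j$. It suffices to extend a $(j-1,\theta)$-embedding $F$ to a $(j,\theta)$-embedding. First extend it to any map $F\colon P_jX\times X\to\mathbb R^m$.

Put $Z=\exp_jX$, $Z_0=\exp_{j-1}X$ and $d=jn$. Let $\mathcal B$ consist of the maps $b\colon P_jX\times X\to\mathbb R^m$ vanishing on $P_{j-1}X\times X$. For $|S|=j$, let $\Phi(S)$ consist of those $b$ for which $F_\mu+b_\mu$ is injective on $A_\theta(\mu)$ for all $\mu\in P(S)$. Nearby $j$-point sets are in canonical bijection, so $\Phi$ is open. We must check the remaining hypotheses of Lemma 3.2.

By restriction to $P(S)\times S$, the set $\Phi(S)$ is homotopy equivalent to a fiber of the fibration of Lemma 3.1, where $\Omega_T$ consists of the maps $S\to\mathbb R^m$ injective on $T$. So it is $(j-1)(m-2)$-connected. This suffices, because
$$(j-1)(m-2)\ge jn-1\iff(j-1)(m-n-2)\ge n-1 .$$

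To verify $(*)$, fix $S_0\in Z_0$. We may assume that $|F_\nu(x)-F_\nu(y)|>\varepsilon$ for all $\nu\in P(S_0)$ and all distinct $x,y\in A_\theta(\nu)$. For $S$ near $S_0$, let $x\mapsto\bar x$ be the nearest point map $S\to S_0$, and let $\bar\mu$ be the image of $\mu\in P(S)$. If $S$ is close enough, then $|F_\mu(x)-F_{\bar\mu}(\bar x)|<\varepsilon/4$ on $P(S)\times S$. Put
$$e_\mu(x)=F_\mu(x)+b_\mu(x)-F_{\bar\mu}(\bar x).$$
Let $\Phi'$ consist of those $b\in\Phi(S)\cap\mathcal B_\varepsilon$ for which $|e|<\varepsilon/2$ on $P(S)\times S$. It contains $\Phi(S)\cap\mathcal B_{\varepsilon/4}$.

Suppose that $|e|<\varepsilon/2$. Then $|b|<\varepsilon$ on $P(S)\times S$. Points $x,y\in A_\theta(\mu)$ with $\bar x\ne\bar y$ are automatically separated by $F_\mu+b_\mu$, since $\bar x,\bar y\in A_\theta(\bar\mu)$. If $\bar x=\bar y$, they are separated exactly when $e_\mu(x)\ne e_\mu(y)$.

So $\Phi'$ is also equivalent to a fiber in Lemma 3.1. Now $\Omega_T$ consists of the maps from $S$ to the $\varepsilon/2$-ball that are injective on the intersection of $T$ with each fiber of $S\to S_0$. If $|S_0|=1$, this is the previous cube. Otherwise it is a product of cubes, each constant in some direction, and hence cartesian. In both cases $\Phi'$ is $(d-1)$-connected. ∎

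### Construction of the formal complement

In this subsection $U_1,\dots,U_p$ denote pairwise disjoint open subsets of a compact set $K$, and $d_i\in[0,n]$ are integers with $\dim U_i\le d_i$. Put $U_T=\bigcup_{i\in T}U_i$. If $\mathcal D$ is a contravariant functor from closed sets to chain complexes, $\mathcal D(K;U_1,\dots,U_p)$ denotes the total homotopy fiber of the cube $T\mapsto\mathcal D(K\setminus U_T)$. It is acyclic if some $U_i$ is empty.

**Lemma 3.3.** *Let $\mathcal D$ be defined on the closed subsets of a compactum of dimension $\le n$, and let its homology take directed intersections to direct limits. Suppose that for some $k$*

*(i) $H_j\mathcal D(K;U_1,\dots,U_p)=0$ for $j\le k+\sum(n-d_i)$, whenever $p=k+1$;*

*(ii) $H_j\mathcal D(S)=0$ for $j\le k(n+2)$, whenever $|S|\le k$.*

*Then $H_j\mathcal D(K)=0$ for all $K$ and all $j\le k$.*

*Proof.* We prove the vanishing in (i) for all $0\le p\le k+1$, by downward induction on $p$ and upward induction on $\sum d_i$. Let $p\le k$, and suppose that $\alpha$ is a nonzero class of degree $j$ in the stated range. For closed $K'\subset K$ put $\mathcal E(K')=\mathcal D(K';U_1\cap K',\dots,U_p\cap K')$. By continuity and Zorn's lemma, we may assume that $\alpha\in H_j\mathcal E(K)$ restricts to zero on every proper closed subset of $K$. Then all $U_i$ are nonempty.

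Suppose that some $U_i$, say $U_1$, has more than one point. Write $U_1=U'\sqcup R\sqcup U''$, with $U',U''$ open and nonempty and $\dim R\le d_1-1$. The square obtained from $\mathcal E(K)$ by deleting $U'$ and $U''$ has total fiber equivalent to $\mathcal D(K;U',U'',U_2,\dots,U_p)$. This has $H_j=0$ by the induction on $p$. The terminal vertex of the square has $H_{j+1}=0$, by the induction on $\sum d_i$ or because $R=\emptyset$. Hence $H_j\mathcal E(K)$ injects into $H_j\mathcal E(K\setminus U')\oplus H_j\mathcal E(K\setminus U'')$, a contradiction.

Otherwise $S=\bigcup U_i$ has $p$ points, and there is a fiber sequence
$$\mathcal D(K;K\setminus S,U_1,\dots,U_p)\to\mathcal E(K)\to\mathcal E(S).$$
The first term has $H_j=0$ by induction. The last has $H_j=0$ by (ii), since $j+p\le k(n+2)$. This is again a contradiction. ∎

**Notation.** Let $X$ be as in Theorem 2.4. Place it in the boundary of the half-space $\mathbb H=\mathbb R^{N-1}\times[0,\infty)$, $N>m$. We take $B^N=\mathbb H\cup\infty$ and $X\sqcup pt=X\cup\infty$, so that $W=\mathbb H\setminus X$. The number $k$ of Theorem 1.2 is no longer needed, and we now put
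$$q=N+6,\qquad k=2q,\qquad l=k(n+2)+2,\qquad\theta=1/k .$$
Fix a $(k+l+1,\theta/4)$-embedding $F$.

Let $\Pi$ be the $l$-skeleton of the full simplex on the set $X$, with the CW topology. It maps continuously to $P_{l+1}X$. For $w\in\Pi$, $\nu\in P_kX$ and $y\in X$ put
$$f^w_\nu(y)=F_\mu(y)-\int F_\mu\,dw,\qquad\text{where }\mu=\tfrac12(w+\nu).$$
One should think of $f^w$ as $F$ with the origin moved to $w$. The map $f^w_\nu$ is injective on $A_{\theta/2}(\nu)$. If $w=\delta_x$, it vanishes at $x$ and at no other point of $A_\theta(\nu)$.

Let $\Lambda\colon C(X,\mathbb R^m)\to C(\mathbb H,\mathbb R^m)$ be a Dugundji extension operator. It is linear, and $\Lambda g$ takes values in the convex hull of $g(X)$. For a map $z\colon P_kX\to\mathbb R^m$, a number $s\ge0$ and a point $v\in\mathbb H$ put
$$g_{w,z}(y)=z(\delta_y)-f^w_{\delta_y}(y),\qquad\Psi(w,z,s;v)=\big(\Lambda g_{w,z}(v),\ s-\operatorname{dist}(v,X)\big)\in\mathbb R^{m+1}.$$

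A *window* is a triple $(\Pi',r,O)$. Here $\Pi'\subset\Pi$ is the subcomplex spanned by a nonempty subset of $X$, $r\in(0,\infty]$, and $O$ is either $\mathbb H$ or an open half-ball centered on $\partial\mathbb H$. We require that $\Psi\neq0$ whenever $w\in\Pi'$, $\|z\|<r$, $s<r$ and $v\notin O$. Note that $\Pi'$ is $(l-1)$-connected. Given a window and a closed $K\subset X$, define
$$G(K)=\{(w,z)\mid w\in\Pi',\ \|z\|<r,\ z(\nu)\notin f^w_\nu(A_\theta(\nu))\text{ for all }\nu\in P_kK\},$$
$$\mathcal V(K)=\{(w,z,s)\mid w\in\Pi',\ \|z\|<r,\ 0\le s<r,\text{ and }(w,z)\in G(K)\text{ if }s=0\}.$$
We identify $G(K)$ with $G(K)\times0$. Clearly $\mathcal V(K)\simeq\Pi'$.

For open $O'\subset\mathbb H$, let $\mathcal L_j(O')$ consist of the singular $(m+1-j)$-cochains of $W$ that vanish outside a compact subset of $O'$. Since $X\subset\partial\mathbb H$, we have $H_j\mathcal L(O')=H_c^{m+1-j}(O')$. Fix a cocycle $u$ generating $H^{m+1}(\mathbb R^{m+1},\mathbb R^{m+1}\setminus0)$. The slant product $\phi(\sigma)(\tau)=\pm u(\Psi_\#(\sigma\times\tau))$ is a chain map
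$$\phi\colon C_*(\mathcal V(K),G(K))\to\mathcal L(O\setminus K).$$
Indeed, the zeros of $\Psi$ over a singular simplex $\sigma$ project to a compact subset of $O\setminus K$, and $\Psi$ has no zeros with $s=0$ and $v\in W$. Let $\mathcal D(K)$ be the mapping cone of $\phi$. All of this is natural in $K$ and under inclusion of windows.

We record how $\phi$ is evaluated.

$(**)$ *If $\alpha$ is a relative $m$-cycle and $y\in K$, then the value of $\phi(\alpha)$ on the vertical ray from $y$ is, up to sign, the degree of $(w,z)\mapsto g_{w,z}(y)\in\mathbb R^m\setminus0$ on $\partial\alpha$.*

Indeed, this value is the degree of $(\Lambda g_{w,z}(y,t),\,s-t)$ on $\alpha\times[0,t_1]$, for large $t_1$. This map deforms to $(g_{w,z}(y),\,s-t)$ without zeros on the boundary. After enlarging the interval to $[-1,t_1]$, it deforms in the same way to $(g_{w,z}(y),-t)$.

Call $K$ *regular* for the window if, for all $w\in\Pi'$ and $\nu\in P_kX$,
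$$|f^w_\nu(y)|<r\ \text{ for }y\in K\cap O,\qquad|f^w_\nu(y)|\ge r\ \text{ for }y\in(K\setminus O)\cap A_\theta(\nu).$$
Closed subsets of regular sets are regular. The whole of $X$ is regular for the window $(\Pi,\infty,\mathbb H)$.

For a family $Z\subset\exp_kX$, define $\Gamma(Z)$ in the same way as $G(K)$, but with $z$ defined, and constrained, on $P(Z)$. Thus $\Gamma(\emptyset)=\Pi'$, and $\Gamma$ takes unions to fiber products. The restriction $G(K)\to\Gamma(\exp_kK)$ is a natural homotopy equivalence.

**Lemma 3.4.** *Let $K$ be regular.*

*(a) For families $Z'\subset Z\subset\exp_kK$, the restriction $\Gamma(Z)\to\Gamma(Z')$ is a Serre fibration.*

*(b) If $Z=\exp_kK$ and $Z'=\bigcup_{i=1}^p\exp_k(K\setminus U_i)$, $p\ge1$, this fibration is $c$-connected, where $c=1+\sum(m-2-d_i)$.*

*Hence the cube $T\mapsto G(K\setminus U_T)$ is $c$-cartesian, and $G(K)$ is $1$-connected.*

*Proof.* Let $Q$ be a cube. In (a) let $Q_0$ be a facet of $Q$. In (b) let $\dim Q\le c$ and $Q_0=\partial Q$. We are given $w\colon Q\to\Pi'$ and an admissible $z$ on $Q\times P(Z')\cup Q_0\times P(Z)$, and we must extend $z$ over $Q\times P(Z)$. We do so successively over the families $Z_j=Z'\cup(Z\cap\exp_jK)$.

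At the $j$th step take any continuous extension $z$. Let $\mathcal B$ consist of the maps $b\colon Q\times P(Z_j)\to\mathbb R^m$ vanishing on $Q\times P(Z_{j-1})\cup Q_0\times P(Z_j)$. Let $\Phi(S)$ consist of those $b$ for which $z+b$ is admissible over $Q\times P(S)$. This is an open condition on $(S,b)\in Z_j\times\mathcal B$. So $\Phi(S)$ contains a ball of fixed radius about $0$ when $S$ is near $Z_{j-1}$, which gives $(*)$. It remains to estimate the connectivity of $\Phi(S)$ for $S\in Z_j\setminus Z_{j-1}$.

We first make the deleted points stationary. Contract $Q\times P(S)$ linearly to $(a_0,\beta)$, where $\beta$ is the barycenter. Along the segment from $(a,\nu)$, the images $y_t$ under $f$ of the points $y\in O\cap A_{\theta/2}(\nu)$ remain distinct and inside the $r$-ball. By compactness they stay at least $3\eta$ from each other and from its boundary, for a fixed $\eta>0$. Subdivide the time interval so that they move less than $\eta/2$ on each piece $[t,t']$. Compose the homeomorphisms
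$$\xi\mapsto\xi+\sum_{y\in S\cap O}\chi(\nu(y))\,\max\Big(0,1-\frac{|\xi-y_t|}\eta\Big)\,(y_{t'}-y_t),$$
where $\chi\colon[0,1]\to[0,1]$ is continuous, equal to $0$ on $[0,\theta/2]$ and to $1$ on $[\theta,1]$. We obtain homeomorphisms of the $r$-ball, continuous in $(a,\nu)$, that take $f^{w(a)}_\nu(y)$ to $f^{w(a_0)}_\beta(y)$ for all $y\in O\cap A_\theta(\nu)$.

Thus $\Phi(S)$ is equivalent to a space of lifts over $Q$, rel $Q_0$, in the fibration of Lemma 3.1, where $\Omega_T$ is the $r$-ball minus $f^{w(a_0)}_\beta(T\cap O)$. This cube is $(1+j(m-2))$-cartesian, and even cartesian if $S\not\subset O$. So $\Phi(S)$ is weakly contractible in (a), and $(j(m-2)-c)$-connected in (b).

In (b), the members of $Z_j\setminus Z_{j-1}$ meet every $U_i$. So this space is empty for $j<p$, and otherwise its dimension is at most
$$\sum d_i+(j-p)n\le j(m-2)-c+1 .$$
Lemma 3.2 therefore applies in both cases. For the last assertion take $p=1$ and $U_1=K$; then $c\ge2$. ∎

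**Lemma 3.5.** *If $K$ is regular, then $H_j\mathcal D(K)=0$ for $j\le k$.*

*Proof.* We apply Lemma 3.3. Continuity holds because a singular simplex of $G(K)$ or $\mathcal V(K)$, or a cochain in $\mathcal L(O\setminus K)$, remains one when $K$ is replaced by a small closed neighborhood.

For $p\ge2$ the cube of the complexes $C_*\mathcal V(K\setminus U_T)$ has acyclic total fiber. So does the corresponding cube for $\mathcal L$, by Mayer–Vietoris. Hence $\mathcal D(K;U_1,\dots,U_p)$ is equivalent to the total fiber for $C_*G$, shifted up by two degrees. By Lemma 3.4 and (BM2), it is acyclic in degrees $\le\sum(m-2-d_i)$. Since $m-2\ge n+1$, this gives (i).

Let $|S|\le k$. By Lemma 3.4(a) and the connectivity of $\Pi'$, fixing $w$ does not change $H_j(\mathcal V(S),G(S))$ for $j\le l-2$. With $w$ fixed, $\mathcal V(S)$ becomes contractible. By the previous proof and Lemma 3.1, evaluation at $\beta$ identifies $G(S)$, up to homotopy, with the $r$-ball minus $f^w_\beta(S\cap O)$. So the relative homology is $\mathbb Z^{S\cap O}$ in degree $m$. Its coordinates are the winding numbers of $z(\beta)$ about the points $f^w_\beta(y)$.

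The homology of $\mathcal L(O\setminus S)$ is also $\mathbb Z^{S\cap O}$ in degree $m$, and its coordinates are the values on vertical rays. Finally, $z(\nu)-f^w_\nu(y)$ does not vanish as $\nu$ moves straight from $\beta$ to $\delta_y$. So $\phi$ matches these coordinates up to sign, by $(**)$. This gives (ii). ∎

The main difficulty is that $X$ need not be regular for any small window. The image of a point may lie inside the $r$-ball for some $\nu$ and outside it for others. We get around this by using infinitely many scales at once.

Fix $x\in X$. Choose numbers $\varepsilon_1>r_1>\varepsilon_2>r_2>\cdots$ tending to $0$. Let $O_i$ be the $\varepsilon_i$-neighborhood of $x$ in $\mathbb H$, and let $\Pi_i$ be spanned by $X\cap O_{i+1}$. We require, for all $w\in\Pi_i$ and all $\nu$, that

- $\Psi\ne0$ if $\|z\|<r_i$, $s<r_i$ and $v\notin O_i$;
- $|f^w_\nu(y)|\ge r_i$ if $y\in A_\theta(\nu)\setminus O_i$;
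- $|f^w_\nu(y)|<r_i$ if $|y-x|\le\varepsilon_{i+1}$.

Given $\varepsilon_i$, the first two conditions hold for small $r_i$ and $\varepsilon_{i+1}$. This follows from compactness, since $f^{\delta_x}_\nu$ does not vanish on $A_\theta(\nu)\setminus x$. The third then holds for still smaller $\varepsilon_{i+1}$, by uniform continuity of $F$. A subscript $i$ will refer to the window $(\Pi_i,r_i,O_i)$.

**Proposition 3.6.** *The inverse sequence $\{G_i(X)\}$ is pro-$1$-connected, and $\{H_j\mathcal D_i(X)\}$ is pro-zero for $j\le q$.*

*Proof.* The shells $R_i=\{y\in X\mid\varepsilon_{i+1}<|y-x|<\varepsilon_i\}$ are open and disjoint. A closed set that misses $R_i$ is regular for the $i$th window. For $a=0,\dots,k$, let $U_a$ be the union of the $R_i$ with $i\equiv a\pmod{k+1}$. Consider the $(k+1)$-cubes
$$\mathcal X_i(T)=\Gamma_i(\exp_k(X\setminus U_T))\simeq G_i(X\setminus U_T).$$

**Step 1: each $\mathcal X_i$ contains a cube $\mathcal Y\supset\mathcal X_{i'}$, for some $i'\ge i$, whose $p$-dimensional faces are $(p+1)$-cartesian for all $p\ge1$.** Choose integers $i(T)$ that increase with $T$, such that $i(\emptyset)=i$ and, for $T\neq\emptyset$, the residue of $i(T)$ modulo $k+1$ lies in $T$. Let $\mathcal Y(T)$ consist of the elements of $\mathcal X_i(T)$ whose restrictions lie in $\mathcal X_{i(T')}(T')$ for all $T'\supset T$. Let $i'$ be the largest $i(T)$.

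For a proper subset $T$, consider the map from $\mathcal Y(T)$ to the limit of the $\mathcal Y(T')$, $T'\supsetneq T$. It is a pullback of the corresponding map for $\mathcal X_{i(T)}$. If $T\ne\emptyset$, then $X\setminus U_T$ is regular for the window $i(T)$. By Lemma 3.4 the map is then a $(p+1)$-connected fibration, where $p=k+1-|T|$. If $T=\emptyset$, the map is a homeomorphism, because a set of at most $k$ points misses some $U_a$.

Hence these limits are homotopy limits, and the claim holds for the faces containing the terminal vertex. Any other face is the source of a map of cubes which forms a face of one higher dimension. The claim for it follows from [Go; 1.6], by induction on its distance from the terminal vertex.

**Step 2.** All edges of $\mathcal Y$ are $2$-connected, and its terminal vertex is $1$-connected by Lemma 3.4. So $\mathcal Y(\emptyset)$ is $1$-connected. This proves the first assertion.

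Apply (BM2) to the face of $\mathcal Y$ indexed by $T\subset\{1,\dots,q\}$. As in the proof of Lemma 3.5, it follows that $\{H_j\mathcal D_i(X;U_1,\dots,U_q)\}$ is pro-zero for $j\le q$. For $T\ne\emptyset$ and $j\le2q$, Lemma 3.5 shows that $H_j\mathcal D_i(X\setminus U_T)=0$ for infinitely many $i$. So the homotopy limit of these complexes over the nonempty $T\subset\{1,\dots,q\}$ has pro-zero homology in degrees $\le q$. The second assertion follows from the exact sequence of the total fiber. ∎

*Proof of Theorem 2.4.* Put $(\mathcal V,\mathcal C)=(\mathcal V(X),G(X))$ for the window $(\Pi,\infty,\mathbb H)$. Fix $w_0\in\Pi$ and $R>1+\sup|f|$. If $w=w_0$, $z$ is constant and $|(z,s)|>R$, put $\pi(w,z,s)=(0,|(z,s)|)$. Otherwise put
$$\pi(w,z,s)=\big(\bar w,\ \min(1,\ \operatorname{diam}\operatorname{supp}w+\|z\|+s)\big),$$
where $\bar w\in\mathbb R^{N-1}$ is the center of mass of $w$. The last coordinate is positive, since $(\delta_x,0)\notin\mathcal C$. We check Definition 2.2 with the single map $\phi\colon C_*(\mathcal V,\mathcal C)\to\mathcal L(W)=C_c^{m+1-*}(W)$.

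Globally, the conditions follow from $\mathcal V\simeq\Pi$ and Lemmas 3.4 and 3.5.

At $x\in X$, the pairs $(\mathcal V_O,\mathcal C_O)$ are cofinal with the pairs $(\mathcal V_i(X),G_i(X))$. So $\phi$ is controlled at $x$, and the conditions follow from $\mathcal V_i(X)\simeq\Pi_i$ and Proposition 3.6.

At $\infty$, the pair $(\mathcal V_O,\mathcal C_O)$ is the exterior of a large ball in $(\mathbb R^m\times[0,\infty),\mathbb R^m)$. There $\Psi=0$ forces $|z|<R$, so that $s$ and $\operatorname{dist}(v,X)$ are large. Thus $\phi$ is controlled at $\infty$. Its source and target there have homology $\mathbb Z$, in degree $m$ only, and it is an isomorphism by $(**)$. ∎

### Realization of a formal complement

Let $X\subset\partial B^N$ have a formal complement $(\mathcal V,\mathcal C)$ in dimension $m\ge6$. Triangulate $W$ so that the simplices form a null family; that is, for each $\varepsilon>0$ only finitely many have diameter greater than $\varepsilon$.

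Call a finite-dimensional locally finite cell complex over $W$ *geometric* if $\pi$ is continuous and proper and the images of the cells form a null family. Call a free chain complex of finite length *geometric* if its basis elements are placed at points of $W$, finitely many in each compact set, and its differential is controlled. A homomorphism between such based groups is controlled iff, for each $\varepsilon$, only finitely many nonzero matrix entries connect points more than $\varepsilon$ apart. So transposes of controlled homomorphisms are controlled.

The finitely supported simplicial cochains of $W$ form a geometric complex $L$, where $L_j$ consists of the $(m+1-j)$-cochains. The restriction $C_c^{m+1-*}(W)\to L$ is an equivalence.

We use the following principle without further mention. Suppose that a problem, such as filling a sphere or a cycle, is attached to each point $e$ of a locally finite family in $W$. Suppose that each problem is solvable, and is solvable over a given neighborhood of $x\in X$ once $e$ is close enough to $x$. Then the solutions can be chosen in a controlled way. Namely, solve each problem over an open set that contains $e$, meets $X$, and has at most twice the infimal possible diameter.

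**Lemma 3.7.** *There is a geometric pair $(V,C)$ such that $V$ has a controlled deformation retraction onto $W$, $C$ is everywhere $1$-connected and contains the vertices of $W$, and $C_*(V,C)$ is controlled chain homotopy equivalent to $L$.*

*Proof.* We follow Wall's finiteness argument [Wa1]. Start with $(V,C)=(W,W^{(2)})$. Conditions 1 and 2 of Definition 2.2 give a controlled map $g\colon(V,C)\to(\mathcal V,\mathcal C)$. We shall attach cells to $(V,C)$ and extend $g$.

A controlled chain map from a geometric complex of dimension $\le N+2$ lifts through any $(N+5)$-equivalence, up to controlled homotopy. The lift and the homotopy can be extended when generators are added. So condition 3 transports $g_\#$ to a controlled map from the cellular complex $C_*(V,C)$ to $L$. Its cone $E$ is geometric. By condition 2 we have, everywhere,
$$H_{j+1}(E)\cong H_j(g|_C)\qquad(j\le N+1),$$
where the right side is the relative homology of the map $C\to\mathcal C$. These isomorphisms are compatible with attaching cells.

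Suppose that $E$ is everywhere acyclic in degrees $\le j+1$, where $j<N$. Initially this holds with $j=1$. Then $E$ has a controlled contraction $h$ in these degrees, and $1-h\partial$ projects $E_{j+2}$ onto the cycles. For each basis element $e$ of $E_{j+2}$, represent the class of $e-h\partial e$ in $H_{j+1}(g|_C)$ by a map $S^j\to C$ with a null-homotopy in $\mathcal C$. This is possible by the relative Hurewicz theorem, and near $X$ by its eventual form [Q1; §5].

Attach a $(j+1)$-cell to $C$ along each of these spheres. The sphere also bounds a disk in the old $V$. Attach a $(j+2)$-cell to $V$ along the union of the two disks, and extend $g$ by condition 2. The new $V$ deformation retracts to the old one, which defines $\pi$ on it. The new $E$ is everywhere acyclic in degrees $\le j+2$.

After the step $j=N-1$, the complex $E$ has top degree $N+2$ and a controlled contraction $h$ below that degree. Let $P$ be the group of top-dimensional cycles. As usual, $\partial+h$ gives an isomorphism, controlled in both directions,
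$$P\oplus E'\cong E'',\qquad E'=E_{N+1}\oplus E_{N-1}\oplus\cdots,\quad E''=E_{N+2}\oplus E_N\oplus\cdots.$$
For each basis element of $E'$, wedge a copy of $(D^{N+1},S^N)$ onto $(V,C)$ at a nearby vertex, and let $g$ be constant on it. Since $L_{N+1}=0$, this replaces $P$ by $P\oplus E'\cong E''$. Now attach cells as above, with $j=N$, along the basis of $E''$. The resulting cone is everywhere acyclic, and so has a controlled contraction. ∎

We may replace $(V,C)$ by a controlled homotopy equivalent simplicial pair.

The next step uses the bounded $\pi$-$\pi$ theorem of Ferry and Pedersen [FP; §7], for the trivial group. Let $(V,C)$ be a finite-dimensional simplicial pair, mapped properly to a metric space so that its simplices have uniformly bounded diameters. Assume that

- each of $V$ and $C$ has coarsely dense image;
- for each $d$ there is a $d'$ such that, in each of $V$ and $C$, maps of $S^0$ and $S^1$ of diameter $\le d$ have null-homotopies of diameter $\le d'$;
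- cap product with a locally finite relative cycle of dimension $\ge6$ gives Poincaré duality by bounded chain homotopy equivalences.

The theorem states that every proper degree one normal map from a manifold pair to $(V,C)$ is then normally bordant to a bounded homotopy equivalence of pairs.

**Lemma 3.8.** *There is an $(m+1)$-manifold $M$ with a proper controlled homotopy equivalence $(M,\partial M)\to(V,C)$.*

*Proof.* **Step 1: duality.** Transpose and invert the equivalence of Lemma 3.7. This gives a controlled chain homotopy equivalence $\psi\colon C_c^{m+1-*}(V,C)\to C_*(V)$ of simplicial (co)chain complexes. Its composition with the augmentation is a locally finite relative $(m+1)$-cycle $[V]$.

Cap product with $[V]$ is a controlled chain map with the same augmentation as $\psi$. Since $V$ is everywhere acyclic, the two maps are controlled homotopic. So this cap product is a controlled chain homotopy equivalence. The other duality map of the pair is one by transposition, and that of $C$ by the five lemma.

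**Step 2: a normal map.** Embed $V$ properly in a half-space of large dimension $c+m+1$, meeting the boundary in $C$. Let $R$ be a regular neighborhood with frontier $R_1$. For any coefficients,
$$H^j(R,R_1)\cong H^{\mathrm{lf}}_{c+m+1-j}(V,C)\cong H^{j-c}(V),$$
which vanishes for $j\ne c$. By obstruction theory, the class dual to $[V]$ is induced by a map $(R,R_1)\to(S^c,*)$. The preimage of a regular value is a framed manifold with a proper degree one map to $(V,C)$.

**Step 3: a metric.** Call a subset of $W\times W$ *small* if its closure in $B^N\times B^N$ lies in $(W\times W)\cup\Delta_X$. Finite unions, inverses and compositions of small relations are small.

Choose symmetric small relations $J_1\subset J_2\subset\cdots$ as follows. Let $J_1$ contain the pairs of points lying in one simplex of $W$ or in the image of one simplex of $V$. Let it also contain the pairs connected by the chain maps and homotopies of Step 1. Choose $J_{i+1}\supset J_i\circ J_i$ so that $J_i$-small maps of $S^0$ and $S^1$ into $V$ or $C$ have $J_{i+1}$-small null-homotopies there. This is possible because $V$ and $C$ are everywhere $1$-connected.

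Let $\rho$ be the largest metric on $W$ that is at most $i$ on each $J_i$ and does not exceed the path metric with unit simplices. It induces the topology of $W$, and its closed balls are compact. A relation is $\rho$-bounded iff it lies in some $J_i$. So the bounded $\pi$-$\pi$ theorem applies over $(W,\rho)$, and the bounded homotopy equivalence that it provides is controlled. ∎

Let $\bar M=M\cup X$ be the closure of the graph of $\pi\colon M\to W$ in $M^+\times B^N$, where $M^+$ is the one-point compactification. It is a finite-dimensional compactum. Put $Y=\partial M\cup X\subset\bar M$.

**Lemma 3.9.** *$Y$ is homeomorphic to $S^m$.*

*Proof.* We use the following theorem of Eilenberg and Wilder [EW]. If a dense subset $A$ of a compactum is uniformly locally $j$-connected for all $j\le p$, then the compactum is $LC^p$. Moreover, maps of $(p+1)$-polyhedra can be approximated by maps into $A$, and maps of $p$-polyhedra can be pushed into $A$ by small homotopies.

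This applies to $\operatorname{Int}M\subset\bar M$ for all $p$. So $\bar M$ is a contractible ANR, and $O\cap\operatorname{Int}M\to O$ is a homotopy equivalence for every open $O\subset\bar M$. Also, $\bar M$ can be pushed off $Y$ by arbitrarily small homotopies. Hence, for $y\in Y$, the systems $\{H_c^*(O)\}$ and $\{H_*(\bar M,\bar M\setminus K)\}$ are pro-zero. Here $O$ runs over the open and $K$ over the closed neighborhoods of $y$.

The theorem also applies to $\partial M\subset Y$ with $p=1$. So $Y$ is $LC^1$ and simply connected. It has the disjoint disks property, by general position in $\partial M$.

Poincaré duality in $\operatorname{Int}M$ gives
$$H^{j+1}(K,K\cap Y)\cong H_{m-j}(\bar M,\bar M\setminus K),\qquad H_c^{j+1}(O\setminus Y)\cong H_{m-j}(O).$$
By the first formula and local contractibility of $\bar M$, the system $\{\tilde H^*(K\cap Y)\}$ is pro-zero. So $Y$ is cohomologically locally connected, and hence homologically locally connected by universal coefficients. An $LC^1$ compactum with this property is $LC^\infty$ [Hu]. Thus $Y$ is a finite-dimensional ANR.

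By the second formula, $Y$ has the cohomology of $S^m$. Also, $\{H_c^j(O\cap Y)\}$ is pro-isomorphic to $\mathbb Z$ for $j=m$ and is pro-zero otherwise. So $Y$ is a homology $m$-manifold and a homotopy sphere.

A connected ANR homology manifold of dimension $\ge5$ that has a manifold point is resolvable [Q2]. If it also has the disjoint disks property, it is a manifold by Edwards' theorem (see [Da]). Finally, $Y\cong S^m$ by the generalized Poincaré conjecture [Ne]. ∎

Since $X\subset Y$, this proves Criterion 2.5 and completes the proof of Theorem 1.2.

## 4. Results on suspensions and products

A formal complement need not have the right dimension, and it need not be proper over $W$. So the genuine complement of a larger compactum can serve as a formal complement of $X$.

*Proof of Theorem 1.4.* The "only if" parts are clear. For the converses we may assume that $j=1$ and, as in §2, that $m\ge6$.

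Let $X'=\Sigma X$ in (a) and $X'=X\times[-1,1]$ in (b). Embed $X'$ in $S^{m+1}$ as in Example 2.3, and put
$$(\mathcal V,\mathcal C)=(D^{m+2}\setminus X',\ S^{m+1}\setminus X').$$
Regard this as a pair over $W=B^N\setminus X$, using nearest points of $X\times0$. Then the system at $x\in X$ is given by the neighborhoods of $(x,0)$. Conditions 1 and 2 of Definition 2.2 hold.

The compactum $X'$ lies in the boundary of the ball $\Sigma B^N$ or $B^N\times[-1,1]$. Its complement $W'$ in that ball is $W\times(-1,1)$ or $W\times[-1,1]$, respectively. Example 2.3 joins $C_*(\mathcal V,\mathcal C)$ to $C_c^{m+2-*}(W')$ by equivalences.

Let $W''\subset W'$ be the open tube $|t|<\frac12\operatorname{dist}(v,X)$. Write $C_c^*(W'')$ for the cochains of $W'$ with compact support in $W''$. Inclusion and integration over the fibers of the tube give controlled chain maps
$$C_c^{m+2-*}(W')\leftarrow C_c^{m+2-*}(W'')\to C_c^{m+1-*}(W).$$
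The right map is an equivalence. The left map is a pro-isomorphism on homology at each point $(x,0)$. In (a) it is also a global isomorphism on homology. The same holds in (b), because $H_c^{*+1}(W)\cong\tilde H^*(X)=0$, so that all the global groups vanish.

Thus $(\mathcal V,\mathcal C)$ is a formal complement of $X$ in dimension $m$. By Criterion 2.5, $X$ embeds in $S^m$, and hence in $\mathbb R^m$. ∎

**Remark.** Some restriction on the codimension is needed in (b). As noted in [MS; §4], non-simply-connected homology balls give counterexamples in codimension zero.
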